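\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\dr}{\mathrm{dr}\,}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\gen}{\mathrm{gen}\,}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}\,}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\para}{\par\bigskip\noindent\refstepcounter{para}\thepara\ }
\newenvironment{stmt}[1]{\noindent{\sc #1:}\ \itshape}{\par}
\newenvironment{pf}{\par\smallskip\noindent{\sc Proof:}}{\hfill$\Box$\par}

\begin{document}

\title{{\sc Covering Dimension and Generators of $C^*$-Algebras}}
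\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a noncommutative Menger--N\"obeling theorem: a separable $C^*$-algebra of nuclear dimension (or decomposition rank) at most $n \ge 1$ is generated by a generic tuple of $2n+1$ self-adjoint elements. More precisely, for such algebras all obstructions to generation come from finite-dimensional representations. This reduces the generator problem to a subhomogeneous quotient and gives an exact formula for the generator rank. If there are no finite-dimensional representations, a generic element is a generator. A separable unital $C^*$-algebra of nuclear dimension one is singly generated if and only if its character space is planar.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

By the theorem of Menger and N\"obeling, a compact metrizable space $X$ of covering dimension $n$ embeds into $\R^{2n+1}$. Hurewicz showed that a generic continuous map $X \to \R^{2n+1}$ will do; see \cite{HuW}, Chapter V. In algebraic terms, a generic $(2n+1)$-tuple of self-adjoint elements generates $\Ch(X)$. Thus a condition on arbitrarily fine coverings produces one finite system of coordinates.

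Kirchberg and Winter carried covering dimension over to nuclear $C^*$-algebras by colouring completely positive approximations. The result is the decomposition rank $\dr A$ of \cite{KW}, which Winter and Zacharias later relaxed to the nuclear dimension $\dn A \le \dr A$ in \cite{WZ2}. Both became central to classification. In this paper we show that they also have an embedding theorem. To our knowledge it was not known whether a separable $C^*$-algebra of finite decomposition rank has to be finitely generated at all.

Which $C^*$-algebras have a single generator is an old question; see \cite{Na} for an account. Olsen and Zame treated separable algebras which are stable, or unital and $UHF$-stable (\cite{OZ}). Thiel and Winter treated separable unital algebras which absorb the Jiang--Su algebra $\Zh$ (\cite{TW}). Thiel then introduced the generator rank, which measures how long a tuple must be to generate generically (\cite{Th1}). He computed it for subhomogeneous algebras and showed that it is one for $\Zh$-stable algebras which are approximately subhomogeneous or have real rank zero (\cite{Th2}, \cite{Th3}). These results start from a tensor factorization or from subhomogeneous models.

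Here we only assume that $A$ is separable with $\dn A \le n < \infty$. Our main result is Theorem \ref{main}. It implies that, if $k \ge (n+3)/2$, then every generating tuple of at least two self-adjoint elements lifts to a generating tuple of $A$ from the largest quotient whose irreducible representations have dimension less than $k$. It also implies that for noncommutative $A$ the generator rank is
\[
\gr A = \max \Big\{ 1, \; \dim (\Prim_1 A \times \Prim_1 A), \; \sup_{d \ge 2} \Big\lceil \frac{\dim \Prim_d A + 1}{2d-2} \Big\rceil \Big\} ,
\]
where $\Prim_d A$ is the space of kernels of $d$-dimensional irreducible representations. The bound of Menger and N\"obeling follows. No assumption is made on ideals, projections, traces or $K$-theory.

The proof has three parts. In Section 2 we show that a number of generators quadratic in $n$ suffices, by diagonalizing self-adjoint elements on one colour at a time. This uses Lin's theorem on almost commuting matrices and a perturbation lemma from \cite{KW}. In Section 3 we show that a generic self-adjoint element has small spectral multiplicity. The tools are Robert's comparison theorem and a resolvent identity of the kind used in the theory of rank one perturbations (cf.\ \cite{SW}). In Section 4 we store the many generators of Section 2 in off-diagonal blocks of one element with respect to the spectral decomposition of another. That idea is familiar from \cite{OZ} and \cite{TW}; the difference is that here the blocks have to be found inside the algebra generated by a given pair. Sections 5 and 6 contain the conclusions and examples.

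\section{Generators and finite-dimensional representations}

We first recall the subhomogeneous case, which is the model for our main theorem. We then state that theorem and collect the tools for its proof.

\para
A property holds for \emph{generic} points of a complete metric space if it holds on a dense $G_\delta$ set. We write $\her(y) = \overline{yAy}$ for $y \in A_+$, and $\chi_C(a) \in A^{**}$ for the spectral projections of $a \in A_\sa$. For $\alpha < \beta$ let $g_{\alpha,\beta}$ be the function which is $0$ on $(-\infty,\alpha]$, $1$ on $[\beta,\infty)$ and linear in between.

Let $A$ be separable. By $\gen A$ we denote the least number of self-adjoint elements which generate $A$, so $A$ is singly generated iff $\gen A \le 2$. For $c \in A$, the distance from $c$ to $C^*(a_1,\ldots,a_m)$ is an upper semicontinuous function of $(a_1,\ldots,a_m)$. Hence the generating tuples form a $G_\delta$ subset of $A_\sa^m$. The \emph{generator rank} $\gr A$ is the least $r$ such that generating tuples are dense in $\tilde{A}_\sa^{r+1}$, where $\tilde A$ is the smallest unitization (\cite{Th1}). If $A$ is not unital and a tuple generates $\tilde A$, then removing its scalar parts gives a tuple which generates $A$. So generating tuples are then dense in $A_\sa^{r+1}$ as well.

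\para\label{prim}
Let $I_k = I_k(A)$ be the intersection of the kernels of all irreducible representations of dimension less than $k$ (with $I_k = A$ if there are none). An irreducible representation kills $I_k$ iff its dimension is less than $k$. The spectrum $\Prim_d A$ of $I_d/I_{d+1}$ is locally compact, Hausdorff and second countable. Each compact $X \subset \Prim_d A$ is the spectrum of a unital $d$-homogeneous quotient $A_X$ of $A$. By \cite{WZ2}, Section 2, we have $\dim \Prim_d A \le \dn A$, and nuclear dimension is unchanged by passing to matrix algebras or to the unitization. We put $\dim \emptyset = -1$.

\para\label{thiel}
The following is the main result of \cite{Th2}.

\begin{stmt}{Theorem}
If $A \ne 0$ is separable and subhomogeneous, then
\[
\gr A = \max \Big\{ \dim (\Prim_1 A \times \Prim_1 A), \; \max_{d \ge 2} \Big\lceil \frac{\dim \Prim_d A + 1}{2d-2} \Big\rceil \Big\} .
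\]
\end{stmt}

\para\label{main}
Our main theorem will be proved in \ref{proof-main}.

\begin{stmt}{Theorem}
Let $A$ be a separable $C^*$-algebra of finite nuclear dimension and let $m,k \ge 2$. The following are equivalent:\\
(i) $\dim \Prim_d A < (m-1)(2d-2)$ for all $d \ge k$.\\
(ii) In every coset of $(I_k)_\sa^m$ in $A_\sa^m$, a generic tuple $(a_1,\ldots,a_m)$ satisfies $I_k \subset C^*(a_1,\ldots,a_m)$.
\end{stmt}

\para\label{cuntz}
We write $\precsim$ for Cuntz subequivalence of positive matrices over $A$ and use the following standard facts (cf.\ \cite{Rd}, Section 2). If $c \le d$ with $c$ self-adjoint and $d$ positive, then $c_+ \precsim d$. We have $c + d \precsim c \oplus d$ for positive $c,d$, with equivalence if $cd=0$. If $c \precsim d$ and $\varepsilon > 0$, there is $v$ with $v^*v = (c-\varepsilon)_+$ and $vv^* \in \her(d)$. We also need Robert's theorem (\cite{Ro}, Theorem 1).

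\begin{stmt}{Theorem}
Let $\dn A \le n$, and let $c,d_0,\ldots,d_n$ be positive matrices over $A$. If for each $i$ there is $r \in \N$ with $c \otimes 1_{r+1} \precsim d_i \otimes 1_r$, then $c \precsim d_0 \oplus \ldots \oplus d_n$.
\end{stmt}

\para\label{orderzero}
All order zero maps are completely positive contractions. An order zero map $\rho$ on a unital $C^*$-algebra has the form $\rho = \rho(1)\pi_\rho$, where $\pi_\rho$ is a $*$-homomorphism into the bidual of the target which commutes with $\rho(1)$. For continuous $g:[0,1] \to [0,1]$ with $g(0)=0$, the map $g(\rho) := g(\rho(1))\pi_\rho$ again has order zero and the same target (\cite{WZ1}). We use two perturbation results whose estimates do not depend on matrix sizes.

(i) (\cite{KW}, Lemma 3.8.) Let $F$ be finite-dimensional, $\rho: F \to A$ of order zero and $e \in A$ a positive contraction with $\|\rho(1)(1-e)\| < \delta < \frac{1}{16}$. Then there is an order zero map $\hat\rho: F \to \her(e)$ with $\|\hat\rho(x) - \rho(x)\| < 8\delta^{1/2}$ for all positive contractions $x$.

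(ii) (\cite{Li}.) For each $\varepsilon>0$ there is $\delta>0$ such that any two self-adjoint contractions in a finite-dimensional $C^*$-algebra whose commutator has norm less than $\delta$ are within $\varepsilon$ of two commuting self-adjoint elements.

\para\label{system}
\emph{From here to the end of Section 4, $A$ is separable and unital with $\dn A \le n$.} By \cite{WZ2}, Proposition 3.2, there are finite-dimensional $C^*$-algebras $F_\lambda^{(i)}$, completely positive contractions $\psi^{(i)}_\lambda: A \to F^{(i)}_\lambda$ and order zero maps $\varphi^{(i)}_\lambda: F^{(i)}_\lambda \to A$, for $i=0,\ldots,n$ and $\lambda \in \N$, such that
\[
\textstyle \sum_i \varphi^{(i)}\psi^{(i)}(a) \approx a \quad \text{and} \quad \psi^{(i)}(a)\psi^{(i)}(b) \approx \psi^{(i)}(1)\psi^{(i)}(ab) \qquad (a,b \in A).
\]
Here and below we suppress $\lambda$, and $\approx$ means that the norm of the difference tends to zero as $\lambda \to \infty$. In particular, $\psi^{(i)}$ sends commuting elements to asymptotically commuting ones.

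Let $q \in F^{(i)}$ be any sequence of central projections and put $h := \varphi^{(i)}(q\psi^{(i)}(1))$. Then
\[
ha \approx \varphi^{(i)}(q\psi^{(i)}(a)) \approx ah \qquad (a \in A).
\]
Indeed, the middle term defines a completely positive map into $A_\infty := \ell^\infty(A)/c_0(A)$ which is dominated by the unital $*$-homomorphism $A \hookrightarrow A_\infty$, so Arveson's Radon--Nikodym theorem applies. For $q=1$ we write $h_i$ for $h$. Thus $h_0,\ldots,h_n$ are central sequences with $\sum_i h_i \approx 1$.

\section{Local diagonalization}

A continuous function can be made locally constant on one colour of a fine covering by a small perturbation. Below we prove an analogue for self-adjoint elements of $A$. We then deduce a local generation theorem with many generators.

\para\label{correction}
\begin{stmt}{Lemma}
Let $\rho: G \to A$ have order zero, where $G$ is finite-dimensional. Let $a \in A_\sa$, $T \in G_\sa$ and a projection $p \in G$ satisfy $\|a\rho(p) - \rho(Tp)\| \le \eta$. Put
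\[
d := g_{\frac14,\frac12}(\rho)(p), \quad \Delta := g_{0,\frac14}(\rho)(T) - a, \quad E := \Delta d + d\Delta - d\Delta d .
\]
Then $\|E\| \le 6\eta$, and $(a+E)q = \pi_\rho(T)q$ for $q := \chi_{[\frac12,1]}(\rho(p))$.
\end{stmt}

\begin{pf}
We have $\Delta d = (\rho(Tp) - a\rho(p))f(\rho(1))$ with $f(s) = g_{\frac14,\frac12}(s)/s \le 2$, which gives the estimate. Since $dq=q$, we get $Eq = \Delta q = \pi_\rho(T)q - aq$.
\end{pf}

\para\label{diagonal}
\begin{stmt}{Lemma}
Let $H \in A_\sa$ commute with a positive contraction $v \in A$. Let $0<t<1$, $i \in \{0,\ldots,n\}$ and a finite set $\Sigma \subset \R$ be given. For each $\lambda$ there are a finite-dimensional $C^*$-algebra $G$, an order zero map $\rho: G \to \her(v)$, an element $T \in G_\sa$, a projection $p \in G$ and $H' \in H + \her(v)_\sa$ with the following properties, where $\sigma: G \to A^{**}$ is the $*$-homomorphism $\chi_{\{1\}}(\rho(1))\rho$:
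\begin{itemize}
\item[(1)] $C^*(1,T)$ is maximal abelian in $G$ and contains $p$, and the spectrum of $T$ misses $\Sigma$;
\item[(2)] $H' \approx H$, and $H'\rho(x) = \rho(Tx)$ for all $x \in G$;
\item[(3)] $\limsup_\lambda \|(1-\sigma(p))h_i v\| \le 2t$;
\item[(4)] $(t^2/2 - h_i)_+ \, \rho(1) \approx 0$;
\item[(5)] if $a \in A_\sa$ commutes with $v$, there are $a_G \in G_\sa$ with $a\rho(p) \approx \rho(a_G p)$.
\end{itemize}
\end{stmt}

\begin{pf}
Drop the index $i$. By \ref{orderzero}(ii) there are commuting self-adjoint $K \approx \psi(v)$ and $K' \approx \psi(Hv)$ in $F$. Put
\[
q := \chi_{[t,\infty)}(K), \quad p := \chi_{[2t,\infty)}(K), \quad G := qFq, \quad \rho_0 := g_{t/2,t}(\varphi),
\]
and let $K^{-1}$ denote the inverse of $qK$ in $G$. For $a \in A$ we have $a\varphi(K) \approx ahv \approx \varphi\psi(av)$. Multiplying from the right by $\pi_\varphi(K^{-1})$ and by a fixed bounded function of $\varphi(1)$ gives
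\[
a\rho_0(q) \approx \rho_0(\psi(av)K^{-1}). \tag{$*$}
\]
Choose a maximal abelian subalgebra of $G$ containing $qK$ and $qK'$, and in it a self-adjoint generator $T \approx K'K^{-1}$ whose spectrum misses $\Sigma$. Then (1) holds, and $H\rho_0(q) \approx \rho_0(T)$ by $(*)$.

Let $\kappa$ be a continuous real function which vanishes on $(-\infty,t]$ and equals $s^{-1/2}$ for $s \ge 2t$. For $a$ as in (5) put $a_G := \kappa(K)\psi(av)\kappa(K)$; this is a bounded sequence. As $\psi(av)$ asymptotically commutes with $K$, $(*)$ gives $a\rho_0(p) \approx \rho_0(a_Gp)$.

Next, $hv \approx \varphi(1)\pi_\varphi(K)$. Functional calculus in the two commuting factors shows that
\[
\limsup_\lambda \|(1-\rho_0(p)^j)hv\| \le 2t \quad (j \in \N),
\]
and that $(t^2/2 - hv)_+$ annihilates $\rho_0(q)$ in $A_\infty$. There $h$ and $v$ are commuting positive contractions, so $(t^2/2-h)_+$ and $(t^2/2-v)_+$ annihilate $\rho_0(q)$ as well. By \ref{orderzero}(i) there are order zero maps $\hat\rho: G \to \her(v)$ with $\|\hat\rho - \rho_0|_G\| \to 0$. Put $\rho := g_{\frac12,\frac34}(\hat\rho)$.

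Now (4) and (5) pass from $\rho_0$ to $\hat\rho$, and then to $\rho$ by multiplying from the right with a bounded function of $\hat\rho(1)$. Property (3) follows from $\|(1-\sigma(p))\hat\rho(p)^j\| \le (3/4)^j$ by letting $j \to \infty$. Finally, apply Lemma \ref{correction} to $\hat\rho$, $H$, $T$ and $1_G$, and put $H' := H+E$. This gives (2), and $E \in \her(v)$ since $H$ commutes with $v$.
\end{pf}

\para\label{many}
From now on let $m_0 := (n+1)(n+3)$.

\begin{stmt}{Proposition}
Let $y,e \in A_+$ with $ey=y$. Let $Z_1,\ldots,Z_{m_0} \in A_\sa$, $c \in \her(y)_\sa$ and $\varepsilon>0$. Then there are $z_j \in \her(e)_\sa$ with $\|z_j\| < \varepsilon$ such that $c$ is within $\varepsilon$ of
\[
B := C^*(1,y,Z_1+z_1,\ldots,Z_{m_0}+z_{m_0}).
\]
\end{stmt}

\begin{pf}
We may assume that $\|c\| \le 1$ and that $y_1c=c$ for a positive contraction $y_1 \in C^*(y)$. It suffices to arrange that $\|[P,c]\| \le \varepsilon/2$ whenever $P$ is a projection commuting with $B$ in some representation of $A$. Indeed, a functional of norm one which vanishes on $B$ has the form $\langle \,\cdot\, \xi,\zeta \rangle$ with unit vectors $\xi,\zeta$. If $P$ projects onto $\overline{B\xi}$, its value at $c$ is $\langle (1-P)cP\xi,\zeta\rangle$. Write $X := [P,c]$ and note that $X = y_1X = Xy_1$. All estimates below are uniform in $P$.

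Let $0<\gamma<t<1$ be constants, to be specified at the end. The elements $H_j := y(Z_j + \|Z_j\| + 1)y$ are strictly positive in $\her(y)$. So there is $\mu>0$ with
\[
\|\chi_{[0,3\mu]}(H_j)y_1\| < \gamma \quad \text{for all } j.
\]
Put $f := g_{\mu/2,\mu}$. If $H = yZy$ for some $Z \in A_\sa$, then $g_{\mu/4,\mu/2}(H) = yd$ for some $d \in eA$. Hence every $E \in \her(f(H))_\sa$ equals $y(dEd^*)y$. In other words, a sufficiently small perturbation of $H$ inside $\her(f(H))$ comes from a small perturbation of $Z$ inside $\her(e)$. We use this without further mention.

Assign $n+3$ of the indices $j$ to each colour $i \in \{0,\ldots,n\}$. The following two steps are carried out for all $i$ with the same large $\lambda$. Fix $i$ and put $u := (1-2h_i/t^2)_+$.

\smallskip
\emph{Step 1: using $n+1$ indices, we arrange that $\|uXh_i\| \le 15(n+1)t$.}

Label these indices by $l=0,\ldots,n$, and let $H$ be the $H_j$ with label $l$. Apply Lemma \ref{diagonal} to $H$, $v = f(H)$, $t$ and the colour $i$. We obtain $H'$, $\rho$, $T$ and $r := \sigma(1)$. By \ref{diagonal}(2), $\rho(1)$ commutes with $H'$. So $v' := (1-\rho(1))f(H')$ is a positive contraction which commutes with $H'$, and $v'r=0$. By \ref{diagonal}(3), (4) and the choice of $\mu$,
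\[
\limsup_\lambda \|(1-r)h_iy_1\| \le 2t+\gamma, \qquad \limsup_\lambda \|y_1u(1-v')\| \le \gamma .
\]
Once $\lambda$ is fixed, apply Lemma \ref{diagonal} again with a new index $\lambda' \to \infty$. This time use $H'$, $v'$, the constant $\gamma$, the colour $l$, and the spectrum of $T$ as $\Sigma$. We obtain $H''$ and a projection $r'$ with
\[
\limsup_{\lambda'} \|v'h_l'(1-r')\| \le 2\gamma ,
\]
where $h'_l$ is $h_l$ at the index $\lambda'$. We choose $z_j$ so that $H'' \in B$.

Since $H''r = H'r$, the projections $r$ and $r'$ lie under spectral projections of $H''$ for disjoint sets. Thus $r'Pr=0$. Up to an error which is small for large $\lambda$ and then large $\lambda'$, we get
\[
\|y_1u\,h_l'\,P\,h_iy_1\| \le 2t+4\gamma < 6t .
\]
Summing over $l$, we may assume that $\|y_1uPh_iy_1\| \le 7(n+1)t$. The claim follows, because $uXh_i \approx [\,y_1uPh_iy_1\,,c\,]$.

\smallskip
\emph{Step 2: using the other two indices, we arrange that $\|h_iXh_i\| \le 21\gamma$.}

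Let $H$ be the $H_j$ for the first index and $Z$ the $Z_j$ for the second. Apply Lemma \ref{diagonal} to $H$, $v=f(H)$, the constant $\gamma$ and the colour $i$, and choose the first perturbation so that $H' \in B$. Put $\tilde f := g_{\mu,2\mu}$. The elements $\tilde f(H)Z\tilde f(H)$ and $\tilde c := \tilde f(H)c\tilde f(H)$ commute with $v$; let $Z_G$ and $c_G$ be the corresponding elements from \ref{diagonal}(5).

Let $e_\alpha$ be the spectral projection of $T$ for the eigenvalue $\alpha$. After a perturbation tending to zero, $e_\beta Z_Ge_\alpha \ne 0$ whenever $e_\alpha$ and $e_\beta$ lie in the same matrix block. Lemma \ref{correction} gives self-adjoint $E \approx 0$ in $\her(y)$ with
\[
(\tilde f(H')Z\tilde f(H') + E)\sigma(p) = \sigma(Z_Gp).
\]
We take $E$ as the second perturbation, so $Z' := Z+E \in B$.

Put $p_* := p\chi_{[2\mu,\infty)}(T)$, $r_* := \sigma(p_*)$, $Q := r_*Pr_*$ and $q_\beta := \chi_{\{\beta\}}(H')$. We have $q_\beta\sigma(x) = \sigma(e_\beta x)$ for $x \in G$, and $P$ commutes with $q_\beta$. Hence $\sigma(e_\beta)P\sigma(e_\alpha) = 0$ for $\alpha \ne \beta$. If $e_\alpha,e_\beta \le p_*$, then $\tilde f(\alpha) = \tilde f(\beta) = 1$, so $q_\beta Z'\sigma(e_\alpha) = \sigma(e_\beta Z_Ge_\alpha)$. Therefore
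\[
Q\sigma(e_\beta Z_Ge_\alpha) = \sigma(e_\beta)PZ'\sigma(e_\alpha) = \sigma(e_\beta)Z'P\sigma(e_\alpha) = \sigma(e_\beta Z_Ge_\alpha)Q .
\]
It follows that $Q$ commutes with $\sigma(p_*Gp_*)$, and so
\[
r_*[P,\tilde c]r_* \approx [Q,\sigma(p_*c_Gp_*)] = 0 .
\]
Since $\|c-\tilde c\| \le 2\gamma$, we get $\limsup \|r_*Xr_*\| \le 4\gamma$. Moreover $r_* = \chi_{[2\mu,\infty)}(H')\sigma(p)$, so \ref{diagonal}(3) and the choice of $\mu$ give $\limsup \|(1-r_*)h_iy_1\| \le 4\gamma$. As $\|X\| \le 2$, we obtain $\limsup \|h_iXh_i\| \le 20\gamma$.

\smallskip
To conclude, note that $1-u$ is $h_i$ times a function of $h_i$ bounded by $2/t^2$. So $\|Xh_i\| \le 15(n+1)t + 42\gamma/t^2$ for each $i$. Since $\sum_i h_i \approx 1$, choosing first $t$ and then $\gamma$ small enough gives $\|X\| \le \varepsilon/2$.
\end{pf}

\section{Spectral multiplicity}

A generic map from an $n$-dimensional space to the self-adjoint matrices has eigenvalue multiplicities bounded in terms of $n$. We now prove a version of this for $A$, in which a positive element $x$ serves as the unit of rank. It leads to Proposition \ref{large}, which says that for a generic pair $(a,b)$ the representations of $C^*(1,a,b)$ in which $a$ has few spectral values play no role.

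\para\label{frames}
In \ref{frames}--\ref{cyclic} we fix $x \in A_+$ and put $p_s := \chi_{[s,\infty)}(x)$. Elements of $A^{**}$ act diagonally on rectangular matrices. For $0<s'<s$, an \emph{$(s,s')$-frame} is a contraction $U \in M_{l',l}(A)$ with $U^*Up_s = p_s$ and $p_{s'}U = U$. We note three facts.

(i) An $(s_1,s')$-frame times an $(s,s_1)$-frame is an $(s,s')$-frame.

(ii) If $s_1<s$ and $(x-s_1)_+ \otimes 1_l \precsim Y$, then by \ref{cuntz} and functional calculus there is a contraction $U$ with $l$ columns, $U^*Up_s=p_s$ and $UU^* \in \her(Y)$. It is an $(s,s')$-frame if $p_{s'}Y=Y$.

(iii) Let $C \subset \R$ be closed and let $W$ be a row over $A$. By Dini's theorem on the state space, $\|\chi_C(a)W\|$ is the infimum of $\|f(a)W\|$ over all continuous $f:\R \to [0,1]$ which are $1$ near $C$. So an inequality $\|\chi_C(a)W\|<\eta$ survives small perturbations of $a$ and small enlargements of $C$.

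\smallskip
\begin{stmt}{Definition}
An element $a \in A_\sa$ is $L$-thin at a closed set $C \subset \R$ if for all $l \in \N$, $W \in M_{1,Ll}(A)$, $0<s'<s$ and $\eta>0$ there is an $(s,s')$-frame $U \in M_{Ll,l}(A)$ with $\|\chi_C(a)WU\|<\eta$.
\end{stmt}

\smallskip
It suffices to check countably many instances $(l,W,s',s,\eta)$, and each is an open condition on $a$. Thinness persists when $L$ is increased. By (i), if $a$ is $L$-thin at $C$ and $L'$-thin at $C'$, then it is $LL'$-thin at $C \cup C'$.

\para\label{point}
\begin{stmt}{Lemma}
Let $L_0 := 4(n+1)^3$ and $t \in \R$. A generic $a \in A_\sa$ is $L_0$-thin at $\{t\}$.
\end{stmt}

\begin{pf}
We have to solve one instance after a small perturbation of a given $a$. Choose $s_1 \in (s',s)$ and put
\[
e := g_{s',s_1}(x), \quad \kappa := \tfrac{1}{8(n+1)}, \quad l' := 4(n+1)l .
\]

\emph{Claim.} For $W \in M_{1,(n+1)l'}(A)$ and $\eta>0$ there are $a'$ arbitrarily close to $a$ and a positive matrix $Y$ with $p_{s'}Y=Y$,
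\[
\|\chi_{\{t\}}(a')WY^{1/2}\|<\eta \quad \text{and} \quad (x-s_1)_+ \otimes 1_{l'} \precsim (Y-\kappa^2)_+ \otimes 1_{2(n+1)} .
\]

Granting this, cut a row $W$ of length $L_0l$ into $n+1$ rows of length $(n+1)l'$. Apply the claim to them in turn, using \ref{frames}(iii) to keep the earlier estimates. We get one $a'$ and matrices $Y_0,\ldots,Y_n$; let $Y$ be their direct sum. Theorem \ref{cuntz} gives $(x-s_1)_+ \otimes 1_l \precsim (Y-\kappa^2)_+$. So \ref{frames}(ii) gives an $(s,s')$-frame $U$ with $UU^* \le \kappa^{-2}Y$. Then $\|\chi_{\{t\}}(a')WU\| \le (n+1)\eta/\kappa$, which proves the lemma.

To prove the claim, put $V := We$. For $\theta,\nu>0$ let
\[
\Gamma := (a-t-\mathrm{i}\nu-\mathrm{i}\theta VV^*)^{-1}, \qquad S := \theta V^*\Gamma V \in M_{n+1}(M_{l'}(A)).
\]
From $\mathrm{Im}\,\Gamma = \Gamma^*(\nu+\theta VV^*)\Gamma$ we get
\[
\mathrm{Im}\,S = \theta\nu(\Gamma V)^*(\Gamma V) + S^*S .
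\]
Hence $\|S\| \le 1$ and $\|\Gamma V\|^2 \le (\theta\nu)^{-1}$. For any self-adjoint contraction $X = \mathrm{diag}(X_0,\ldots,X_n)$ with $X_j \in M_{l'}(A)$, put
\[
a' := a+\theta VXV^*, \qquad D := 1+(X+\mathrm{i})S, \qquad Y := eDD^*e .
\]
Then $(a'-t-\mathrm{i}\nu)\Gamma V = VD$, so
\[
\|\chi_{\{t\}}(a')WY^{1/2}\| = \|\chi_{\{t\}}(a')VD\| \le \nu\|\Gamma V\| \le (\nu/\theta)^{1/2}.
\]
Fix a small $\theta$ and then $\nu<\theta\eta^2$. This fixes $S$, and it remains to choose $X$ so that $Y$ is large enough.

Put $D_{j,\pm} := 1+(\mathrm{i} \pm 1)S_{jj}$ and $w_{j,\pm} := eD_{j,\pm}D_{j,\pm}^*e$, so $\|w_{j,\pm}\| \le 6$. Since $(\mathrm{i}+1)D_{j,-} - (\mathrm{i}-1)D_{j,+} = 2$, we have
\[
w_{j,+}+w_{j,-} \ge e^2 \quad \text{in } M_{l'}(A).
\]
Take approximations as in \ref{system} for $M_{l'}(A)$. Fix $j$ and write $\psi,\varphi$ for the maps of colour $j$. In every matrix block of $F^{(j)}$, the rank of $(\psi(e^2)-2\kappa)_+$ is at most the sum of the ranks of the two elements $(\psi(w_{j,\pm})-\kappa)_+$. So there are central projections $q_\pm$ with sum $1$ such that, for $w := q_+\psi(w_{j,+})+q_-\psi(w_{j,-})$,
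\[
P := \chi_{(2\kappa,\infty)}(\psi(e^2)) \precsim Q \oplus Q, \quad \text{where } Q := \chi_{(\kappa,\infty)}(w).
\]
Using the order zero map $(\varphi-2\kappa)_+$ and functional calculus, we obtain
\[
(\varphi\psi(e^2)-2\kappa)_+ \precsim (\varphi(P)-2\kappa)_+ \precsim (\varphi(Q)-2\kappa)_+ \otimes 1_2 \precsim (\varphi(w)-2\kappa^2)_+ \otimes 1_2 .
\]

The elements $h_\pm := \varphi(q_\pm\psi(1))$ are orthogonal central sequences. Put $\mu := \kappa^2/7$ and $X_j := g_{0,\mu}(h_+)-g_{0,\mu}(h_-)$. In the sequence algebra,
\[
Y_{jj} \ge eD_{jj}D_{jj}^*e \ge (h_+-\mu)_+w_{j,+} + (h_--\mu)_+w_{j,-} \ge \varphi(w)-6\mu .
\]
For large $\lambda$ it follows that $\varphi(w)-2\kappa^2 \le Y_{jj}-\kappa^2 \le ((Y-\kappa^2)_+)_{jj}$, whence $(\varphi(w)-2\kappa^2)_+ \precsim (Y-\kappa^2)_+$. Also, for large $\lambda$ the sum $\sum_j(\varphi^{(j)}\psi^{(j)}(e^2)-2\kappa)_+$ is within $\frac12$ of $e^2$. Therefore
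\[
(x-s_1)_+ \otimes 1_{l'} \precsim (e^2-\tfrac12)_+ \otimes 1_{l'} \precsim (Y-\kappa^2)_+ \otimes 1_{2(n+1)} .
\]
\end{pf}

\para\label{intervals}
Next we treat all spectral values at once. It will be important that the number $R$ below does not depend on $\eta$. Put $L := 2L_0^2$.

\begin{stmt}{Lemma}
For $a \in A_\sa$ and $\delta>0$ there is $R \in \N$ with the following property. Given $W \in M_{1,Ll}(A)$, $0<s'<s$ and $\eta>0$, there are $a' \in A_\sa$ with $\|a'-a\|<\delta$, rational numbers $\tau_0<\ldots<\tau_R$ with the spectrum of $a'$ in $(\tau_0,\tau_R)$, and $(s,s')$-frames $U_r \in M_{Ll,l}(A)$ such that
\[
\|\chi_{[\tau_{r-1},\tau_r]}(a')WU_r\| < 2\eta \qquad (r=1,\ldots,R).
\]
In particular, a generic $a \in A_\sa$ is $L$-thin at every point of $\R$.
\end{stmt}

\begin{pf}
Choose rationals $t_0<\ldots<t_q$ with gaps less than $\delta/2$, $t_0<-\|a\|-\delta$ and $t_q>\|a\|+\delta$. Put $R := 2q$. By Lemma \ref{point}, after moving $a$ by less than $\delta/2$ we may assume that it is $L_0$-thin at each $t_j$.

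Choose $s'<s_1<s_2<s$ and put $e := g_{s_1,s_2}(x)$. For $j=1,\ldots,q$ there is an $(s_1,s')$-frame $V_j \in M_{Ll,2l}(A)$ with $\|\chi_{\{t_{j-1},t_j\}}(a)WV_j\|<\eta$. By \ref{frames}(iii) there is a continuous $f_j:\R \to [0,1]$, supported in a compact interval $C_j \subset (t_{j-1},t_j)$, such that $W_j := f_j(a)WV_j$ satisfies
\[
\|\chi_{[t_{j-1},t_j]}(a)WV_j - W_j\|<\eta .
\]
Write $W_je = (\xi_j,\zeta_j)$ with rows of length $l$, and put $b_j := \xi_j\xi_j^*$.

Let $c_j$ be the midpoint of $[t_{j-1},t_j]$. Choose a continuous function $g$ which fixes each $t_j$, maps each $(t_{j-1},t_j)$ into itself and equals $c_j$ on $C_j$. Choose $\theta>0$ such that $\theta\eta^2$ is rational and $c_j+\theta(\|b_j\|+\eta^2)<t_j$ for all $j$. Define
\[
\textstyle a' := g(a)+\theta\sum_j b_j .
\]
Then $\|a'-a\|<\delta/2$ and $\chi_{[t_{j-1},t_j]}(a') = \chi_{[t_{j-1},t_j]}(a)$. On the reducing projection $\chi_{C_j}(a)$, which supports $W_j$ and $b_j$, we have $a' = c_j+\theta b_j$. Let the $\tau_r$ be the points $t_j$ and $c_j+\theta\eta^2$. It now suffices to find $(s,s_1)$-frames $U_\pm \in M_{2l,l}(A)$ with
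\[
\|\chi_{[0,\eta^2]}(b_j)W_jU_-\| \le \eta \quad \text{and} \quad \chi_{[\eta^2,\infty)}(b_j)W_jU_+ = 0 ,
\]
for then $V_jU_-$ and $V_jU_+$ serve for the two parts of $[t_{j-1},t_j]$.

Take $U_- := \binom{e}{0}$, so that $W_jU_- = \xi_j$. For $U_+$, let $f$ be continuous with $f(t)=1/t$ for $t \ge \eta^2$, and put
\[
Z := e\binom{-\xi_j^*f(b_j)\zeta_j}{1}.
\]
Then $W_jZ = (1-b_jf(b_j))\zeta_j$ is annihilated by $\chi_{[\eta^2,\infty)}(b_j)$. Since $Z^*Z \ge e^2$, we have $(x-s_2)_+ \otimes 1_l \precsim ZZ^*$. Now \ref{frames}(ii) gives a frame $U_+$ with $U_+U_+^* \in \her(ZZ^*)$, as required.

The last assertion follows from \ref{frames}(iii) and Baire's theorem.
\end{pf}

\para\label{cyclic}
As for operators on Hilbert space, small multiplicity leads to cyclicity.

\begin{stmt}{Proposition}
Let $0<s'<s$, let $V = (v_1,\ldots,v_{2L})$ be a contractive row over $A$ with $V^*Vp_{s'} = p_{s'}$, and let $w \in A$ satisfy $wp_s=w$. For generic $b \in A_\sa$, the element $w$ lies in the closed right ideal $\mathcal{R}(b)$ generated by the elements $b^jv_i$, $j \ge 0$.
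\end{stmt}

\begin{pf}
Assume $\|w\| \le 1$. The condition $\dist(w,\mathcal{R}(b))<\varepsilon$ is open, and we show that it is dense. Given $b$ and $\delta>0$, take $R$ from Lemma \ref{intervals}, and let $\theta,\eta>0$.

Apply Lemma \ref{intervals} to the first half of $V$, with $l=1$. Then use Lemma \ref{point} and \ref{frames}(iii) to make a further small perturbation which is thin at all $\tau_r$, and apply thinness to the second half of $V$. We obtain $b'$ within $\delta$ of $b$ and at most $2R$ compact intervals $C$, each with an $(s,s')$-frame $U_C \in M_{2L,1}(A)$ such that
\[
\|\chi_C(b')VU_C\|<2\eta .
\]
The intervals are of two kinds. The first are the $[\tau_{r-1},\tau_r]$, whose frames are supported in the first $L$ coordinates. The second are pairwise disjoint neighbourhoods of $\tau_1,\ldots,\tau_{R-1}$, whose frames are supported in the last $L$ coordinates.

Choose a partition of unity $(f_C)$ on the spectrum of $b'$ with $f_C$ supported in the interior of $C$, and put
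\[
\textstyle E := \sum_C f_C(b')wU_C^* .
\]
For $C' \ne C$, either $\chi_Cf_{C'}=0$ or $U_{C'}^*U_C=0$. Hence
\[
\chi_C(b')EU_C = f_C(b')w .
\]
Moreover $\|E\| \le 2R$ and $EV^*V=E$. So the unitary $u := \exp(\theta(EV^*-VE^*))$ satisfies $u = 1+O(\theta)$ and
\[
uV(1+\theta E^*V) = V+\theta E+O(\theta^2),
\]
where the implied constants depend only on $R$.

Put $b'' := u^*b'u$, and let $1-P'' \in A^{**}$ be the support projection of $\mathcal{R}(b'')$. Then $\dist(w,\mathcal{R}(b'')) = \|P''w\|$. The projection $P := uP''u^*$ commutes with $b'$, and $PuV=0$. Multiplying the last display by $P\chi_C(b')$ from the left and by $U_C$ from the right gives
\[
\theta\|Pf_C(b')w\| \le 2\eta+O(\theta^2).
\]
Summing over $C$ gives $\|P''w\| \le 4R\eta/\theta+O(\theta)$. We finish by choosing first $\theta$ and then $\eta$ small.
\end{pf}

\para\label{large}
For $a,b \in A_\sa$ and $N \in \N$, let $J_N(a,b)$ be the closed linear span of all products
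\[
b_0\,g_0(a)\,b_1\,g_1(a) \cdots b_N\,g_N(a)\,b_{N+1},
\]
where the $b_i$ are monomials in $a$ and $b$ (possibly $1$) and $g_0,\ldots,g_N$ are continuous functions with pairwise disjoint supports. This is an ideal of $C^*(1,a,b)$. Since primitive ideals are prime, an irreducible representation $\pi$ of $C^*(1,a,b)$ is nonzero on $J_N(a,b)$ iff the spectrum of $\pi(a)$ has more than $N$ points.

\smallskip
\begin{stmt}{Proposition}
Let $N,k \in \N$ and $k' \ge \max\{k,2L^{N+1}\}$. In every coset of $(I_k)_\sa^2$ in $A_\sa^2$, a generic pair $(a,b)$ satisfies $I_{k'} \subset \overline{J_N(a,b)A}$.
\end{stmt}

\begin{pf}
We first show that such pairs are dense in $A_\sa^2$. A $C^*$-algebra with an irreducible representation of dimension at least $k'$ receives a nonzero order zero map from $M_{k'}$ (Glimm's lemma, \cite{RR}, Proposition 3.10). Such maps lift from quotients (\cite{KW}, 2.4). So there are countably many order zero maps $\rho: M_{k'} \to A$ such that the elements $x = \rho(e_{11})$ generate an ideal containing $I_{k'}$. By Lemma \ref{intervals}, a generic $a$ is $L$-thin at every point with respect to each of these $x$. Fix such an $a$. It suffices to show that each $w = c(x-s)_+$, with $c \in A$ and $s>0$, lies in $\overline{J_N(a,b)A}$ for generic $b$.

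Choose $0<s_0<s_1<s_2<s$. The row $W$ with entries $g_{0,s_0}(\rho)(e_{i1})$, $1 \le i \le 2L^{N+1}$, satisfies $W^*Wp_{s_0}=p_{s_0}$. Let $S \subset \R$ have at most $N$ points. As $a$ is $L^N$-thin at $S$, there are an $(s_1,s_0)$-frame $U$ with $2L$ columns and a continuous $f_S: \R \to [0,1]$, equal to $1$ near $S$, with $\|f_S(a)WU\|<\frac12$. Then $Z := (1-f_S(a))WU$ satisfies $p_{s_1}Z^*Zp_{s_1} \ge \frac14p_{s_1}$, so $(x-s_1)_+ \otimes 1_{2L} \precsim ZZ^*$. By \ref{frames}(ii) there is a contractive row $V_S$ of length $2L$ with
\[
V_S^*V_Sp_{s_2}=p_{s_2} \quad \text{and} \quad V_SV_S^* \in \her(1-f_S(a)).
\]

By compactness there are $S_1,\ldots,S_r$ such that on any $N$ points of the spectrum of $a$, one of the $f_{S_i}$ is identically $1$. Let $J_i$ be the ideal of $C^*(1,a,b)$ generated by $1-f_{S_i}(a)$. Proposition \ref{cyclic} shows that for generic $b$ we have $w \in \overline{J_iA}$ for all $i$. An irreducible representation which kills $J_N(a,b)$ kills some $J_i$, so $\bigcap_iJ_i \subset J_N(a,b)$. Multiplying $w$ from the left by approximate units of $J_1,\ldots,J_r$ now shows that $w \in \overline{J_N(a,b)A}$.

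It remains to pass to a coset. For $w \in I_{k'}$ and $\varepsilon>0$, the condition $\dist(w,\overline{J_N(a,b)A})<\varepsilon$ is open. Given $(a,b)$, choose a nearby $(a',b') \in A_\sa^2$ which satisfies it. Since $w \in I_k$, it is witnessed by a finite sum of products as above, each multiplied from the right by an element of $I_k$. As $u$ runs through an approximate unit of $I_k$, the pairs
\[
(a+u(a'-a)u, \; b+u(b'-b)u)
\]
converge to $(a',b')$ strictly as multipliers of $I_k$. So they eventually satisfy the condition, and they lie in the coset of $(a,b)$. Baire's theorem completes the proof.
\end{pf}

\section{Hereditary subalgebras inside $C^*(1,a,b)$}

Think of $b$ as a matrix whose rows and columns are indexed by the spectrum of $a$. Some entries are needed to connect different parts of the spectrum. We show that enough entries are left over to serve as the $m_0$ generators of Proposition \ref{many}.

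\para\label{paths}
Let $a,b \in A_\sa$ and let $\pi$ be an irreducible representation of $C^*(1,a,b)$. A \emph{$\pi$-path} is a finite sequence $(t_0,\ldots,t_l)$ of real numbers such that there are continuous $f_i \ge 0$, supported in arbitrarily small neighbourhoods of the $t_i$, with
\[
\pi(f_l(a)\,b\,f_{l-1}(a) \cdots b\,f_0(a)) \ne 0 .
\]
Initial segments of $\pi$-paths are $\pi$-paths.

\smallskip
\begin{stmt}{Lemma}
If $\pi(J_N(a,b)) \ne 0$, then some $\pi$-path takes more than $N$ values.
\end{stmt}

\begin{pf}
By assumption there is a word $g_l(a)b \cdots bg_0(a)$ which is not killed by $\pi$, where the $g_i$ have compact supports and $N+1$ of these supports are pairwise disjoint. Expand each $g_i$ using a partition of unity of small mesh; one of the resulting words is not killed by $\pi$. Letting the mesh tend to zero, we find a $\pi$-path in the compact set $\prod_i \supp g_i$.
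\end{pf}

\para\label{configuration}
Fix $k \in \N$.

\begin{stmt}{Definition}
A configuration consists of two finite sequences $(t_0,\ldots,t_l)$ and $(t'_0,\ldots,t'_{l'})$, pairwise disjoint compact intervals $C_t$ around their distinct values $t$, and continuous functions $f_i,f_i' \ge 0$ supported in the interiors of $C_{t_i}$ and $C_{t_i'}$, respectively. We require:\\
(i) Each sequence takes at least $k$ values.\\
(ii) There are values $s_1,\ldots,s_{m_0}$ of the first sequence and $s_1',\ldots,s'_{m_0}$ of the second, all distinct and different from $t_l$ and $t'_{l'}$, none of which occurs next to one of the numbers $t_l,t'_{l'}$ in either sequence.
\end{stmt}

\smallskip
For a configuration and $a,b \in A_\sa$ put
\[
w := f_l(a)b \cdots bf_0(a), \quad w' := f'_{l'}(a)b \cdots bf'_0(a), \quad y(a,b) := ww^*+w'w'^* .
\]

\para\label{corner}
\begin{stmt}{Lemma}
In every coset of $(I_k)_\sa^2$ in $A_\sa^2$, a generic pair $(a,b)$ satisfies $y(a,b)\,A\,y(a,b) \subset C^*(1,a,b)$ for all configurations.
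\end{stmt}

\begin{pf}
The element $y(a,b)$ depends continuously on $a$, $b$ and the functions $f_i,f_i'$. By separability and Baire's theorem, we may fix one configuration, $c \in A_\sa$ and $\varepsilon>0$. We must then show that the open condition $\dist(ycy,C^*(1,a,b))<\varepsilon$, with $y=y(a,b)$, is dense in the coset.

Given $(a,b)$, let $B_0$ be the $C^*$-algebra generated by $1$, $a$ and all $f(a)bf'(a)$, where $f$ and $f'$ are supported in the intervals of two consecutive terms of one of the sequences. Then $w,w' \in B_0$. Let $g_j \ge 0$ be a continuous function which is nonzero exactly on the interior of $C_{s_j} \cup C_{s_j'}$. If $t_i=s_j$, then $w \in B_0f_i(a)^{1/3}B_0$, and the same applies to $w'$ and $s'_j$. Hence $y \precsim g_j(a)$ in $B_0$.

Choose $\delta>0$ so that $y_0 := (y-4\delta)_+$ satisfies $\|ycy-y_0cy_0\|<\varepsilon/2$. Put $e := g_{3\delta,4\delta}(y)$ and $e_1 := g_{\delta,2\delta}(y)$. There are $v_1,\ldots,v_{m_0} \in B_0$ with $v_j^*v_j=e_1$ and $v_jv_j^* \in \her(g_j(a))$. Since $y$ is supported under $\chi_{C_{t_l} \cup C_{t'_{l'}}}(a)$, we have $e_1v_j=0$. Also $v_i^*v_j=0$ for $i \ne j$.

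Apply Proposition \ref{many} to $y_0$, $e$ and $Z_j := \mathrm{Re}(e_1bv_j)$. We get arbitrarily small $z_j \in \her(e)_\sa$ such that $y_0cy_0$ is within $\varepsilon/2$ of the $C^*$-algebra generated by $1$, $y_0$ and the $Z_j+z_j$. Define
\[
\textstyle b' := b+\sum_j (z_jv_j^*+v_jz_j).
\]
By \ref{configuration}(i), $w$ and $w'$ vanish in all representations of dimension less than $k$. So $y \in I_k$, and $(a,b')$ lies in the given coset. By \ref{configuration}(ii), replacing $b$ by $b'$ changes none of the generators of $B_0$. Thus $B_0 \subset C^*(1,a,b')$ and $y(a,b')=y$. Finally,
\[
Z_j+z_j = \mathrm{Re}(e_1b'v_j) \in C^*(1,a,b').
\]
So $(a,b')$ satisfies the condition.
\end{pf}

\para\label{hereditary}
\begin{stmt}{Proposition}
Let $K := \max\{k,2m_0+2\}$ and $N := 2K$. In every coset of $(I_k)_\sa^2$ in $A_\sa^2$, a generic pair $(a,b)$ satisfies $J_N(a,b)\,A\,J_N(a,b) \subset C^*(1,a,b)$.
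\end{stmt}

\begin{pf}
Let $(a,b)$ be as in Lemma \ref{corner}, and put $B := C^*(1,a,b)$ and $J := J_N(a,b)$. Let $\pi,\pi'$ be irreducible representations of $B$ which are nonzero on $J$. By Lemma \ref{paths} there are a $\pi$-path and a $\pi'$-path, each with more than $2K$ values. Let $S$ and $S'$ be the sets of their first $K$ distinct values. Stop each path at its first term outside $S \cup S'$.

The shortened paths still visit all of $S$ and $S'$, respectively. Their end values occur only at the ends, so at most two numbers occur next to them. Since $K \ge 2m_0+2$, we can choose $s_j \in S$ and $s_j' \in S'$ as in \ref{configuration}(ii). By the definition of a path, we obtain a configuration with $\pi(w) \ne 0$ and $\pi'(w') \ne 0$. The ideal $J_{\pi,\pi'}$ of $B$ generated by $y(a,b)$ therefore satisfies
\[
\pi(J_{\pi,\pi'}) \ne 0, \quad \pi'(J_{\pi,\pi'}) \ne 0, \quad J_{\pi,\pi'}\,A\,J_{\pi,\pi'} \subset B .
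\]

Let $c \in J_+$, $\varepsilon>0$ and $d := (c-\varepsilon)_+$. The set $\Omega := \{\pi \in \hat B : \|\pi(c)\| \ge \varepsilon\}$ is compact. For fixed $\pi \in \Omega$ there are finitely many $\pi_i'$ such that each element of $\Omega$ is nonzero on some $J_{\pi,\pi_i'}$. Then $d \in \sum_iJ_{\pi,\pi_i'}$. The ideal $J_\pi := \bigcap_iJ_{\pi,\pi_i'}$ satisfies $J_\pi Ad \subset B$, and $\pi(J_\pi) \ne 0$ because $\ker\pi$ is prime. Hence $d$ lies in the closed sum of the ideals $J_\pi$, $\pi \in \Omega$, and so $dAd \subset B$. Taking $c$ strictly positive in $J$ and letting $\varepsilon \to 0$ gives the assertion.
\end{pf}

\section{The embedding theorem}

We can now prove the main theorem and compute the number of generators and the generator rank.

\para\label{proof-main}
{\sc Proof of Theorem \ref{main}:} (ii) $\Rightarrow$ (i). Let $d \ge k$ and let $X \subset \Prim_dA$ be compact. Then $I_k$ maps onto $A_X$, so (ii) implies $\gr A_X \le m-1$. By Theorem \ref{thiel}, $\dim X<(m-1)(2d-2)$. Now use the countable sum theorem for covering dimension.

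(i) $\Rightarrow$ (ii). Unitization changes neither $I_k$ nor $\Prim_dA$ for $d \ge 2$, so we may assume that $A$ is unital. As $I_k$ has no characters, it suffices to show that $I_k \subset B := C^*(1,a_1,\ldots,a_m)$ for a generic tuple in the given coset.

Take $N$ as in Proposition \ref{hereditary} and then $k'$ as in Proposition \ref{large}. Apply both propositions to $(a_1,a_2)$. For a generic tuple, $J := J_N(a_1,a_2)$ satisfies
\[
I_{k'} = I_{k'}I_{k'}^* \subset \overline{JAJ} \subset B .
\]

It remains to treat the finitely many dimensions $d$ with $k \le d<k'$. Write $\Prim_dA$ as the union of an increasing sequence of compact sets $X$. For each $X$, the coset maps onto $(A_X)_\sa^m$ by a continuous open map, and $\gr A_X \le m-1$ by (i) and Theorem \ref{thiel}. So a generic tuple generates all these $A_X$. Then the irreducible representations of $A$ of these dimensions remain irreducible on $B$, and inequivalent ones remain inequivalent.

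Consider the subhomogeneous algebra $C := (B+I_k)/I_{k'}$. An irreducible representation of $C$ which is nonzero on $I_k/I_{k'}$ is the restriction of one of the representations just treated. Any other has dimension less than $k$ and factors through $(B+I_k)/I_k$, onto which $B$ maps. So irreducible representations of $C$ restrict to irreducible representations of $B/I_{k'}$, and inequivalent ones to inequivalent ones. The Stone--Weierstrass theorem for type I algebras (\cite{Di}, 11.1.6) gives $B/I_{k'}=C$. Hence $I_k \subset B$. \hfill$\Box$

\para\label{lifting}
\begin{stmt}{Corollary}
Let $A$ be separable with $\dn A \le n<\infty$, and let $m,k \ge 2$ satisfy $n<(m-1)(2k-2)$. Then every generating $m$-tuple of self-adjoint elements of $A/I_k$ lifts to such a tuple for $A$. In particular, if $A$ is noncommutative and $k \ge (n+3)/2$, then
\[
\gen A = \max\{2,\gen(A/I_k)\}.
\]
\end{stmt}

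\begin{pf}
Condition \ref{main}(i) holds by \ref{prim}. The algebra generated by a generic lift contains $I_k$ and maps onto $A/I_k$, so it is $A$.
\end{pf}

\para\label{rank}
\begin{stmt}{Corollary}
Let $A$ be separable and noncommutative with finite nuclear dimension. Then
\[
\gr A = \max \Big\{ 1, \; \dim (\Prim_1 A \times \Prim_1 A), \; \sup_{d \ge 2} \Big\lceil \frac{\dim \Prim_d A + 1}{2d-2} \Big\rceil \Big\} .
\]
\end{stmt}

\begin{pf}
By the countable sum theorem, unitization does not change the right hand side, which we call $r$. So assume that $A$ is unital. Density of generating tuples passes to quotients, and one self-adjoint element cannot generate $A$. Hence $\gr A \ge r$ by Theorem \ref{thiel}.

Conversely, by Theorem \ref{thiel} the $(r+1)$-tuples which generate $A/I_2$ are dense in $A_\sa^{r+1}$. Condition \ref{main}(i) holds with $k=2$ and $m=r+1$. So each of these tuples is a limit of tuples which generate $A$.
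\end{pf}

\para\label{menger}
\begin{stmt}{Corollary}
Let $A$ be separable with $\dn A \le n$ or $\dr A \le n$, where $1 \le n<\infty$. Then a generic $(2n+1)$-tuple of self-adjoint elements generates $A$.
\end{stmt}

\begin{pf}
Every term in the formula of \ref{rank} is at most $2n$. If $A$ is commutative, use Theorem \ref{thiel} instead.
\end{pf}

\smallskip
The number $2n+1$ is optimal, since there are $n$-dimensional compact polyhedra which do not embed into $\R^{2n}$ (cf.\ \cite{HuW}, Chapter V).

\para\label{single}
\begin{stmt}{Corollary}
Let $A$ be separable with finite nuclear dimension.\\
(i) If $A$ has no nonzero finite-dimensional representation, then the elements which generate $A$ form a dense $G_\delta$ subset of $A$.\\
(ii) If $A$ is unital and $\dn A \le 1$, then $A$ is singly generated iff its character space embeds into the plane.
\end{stmt}

\begin{pf}
(i) Apply Theorem \ref{main} with $m=k=2$; here $I_2=A$.\\
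(ii) Apply Corollary \ref{lifting} with $m=k=2$. We have $A/I_2 = \Ch(\Prim_1A)$, and this algebra is singly generated iff $\Prim_1A$ embeds into $\C$.
\end{pf}

\section{Examples and final remarks}

\para
We list some classes of algebras to which the results apply.

\smallskip
\noindent{\sc Examples:}
(i) A simple, separable, nuclear, $\Zh$-stable $C^*$-algebra has nuclear dimension at most one (\cite{CETWW}, \cite{CE}). By \ref{single}(i), a generic element generates it. For algebras satisfying the universal coefficient theorem, Thiel derived this from classification in \cite{Th2}; that hypothesis is not needed here.\\
(ii) The recent preprint \cite{OAI} proves $\dn(A \otimes \Zh) \le 1$ for every separable nuclear $A$. Combined with \ref{single}(i), this shows that a generic element generates $A \otimes \Zh$, with no assumption of simplicity or of a unit.\\
(iii) Let $\Z$ act on a finite-dimensional compact metrizable space $X$. Then $\Ch(X) \rtimes \Z$ has finite nuclear dimension (\cite{HWu}), so \ref{rank} gives its generator rank. If there are no periodic points, a generic element is a generator. Such an algebra may contain the compact operators as an ideal, in which case it is not $\Zh$-stable.\\
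(iv) The Toeplitz algebra has finite nuclear dimension, by the permanence under extensions in \cite{WZ2}. Its only finite-dimensional irreducible representations are its characters, which form a circle. So its generator rank is two, although it is singly generated.

\para
Finite nuclear dimension cannot be weakened to nuclearity in \ref{main} or \ref{single}(i). The generator rank dominates the real rank (\cite{Th1}), and Villadsen constructed simple, separable, unital, nuclear $C^*$-algebras of arbitrarily large real rank (\cite{Vi}). Our method works with generic elements. It therefore does not decide whether every simple separable nuclear $C^*$-algebra has at least one generator.

\end{document}
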